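\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MO}[1]{\mathrm{MO}\langle #1\rangle}
\newcommand{\BO}[1]{\mathrm{BO}\langle #1\rangle}
\newcommand{\BU}[1]{\mathrm{BU}\langle #1\rangle}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\ImJ}{\mathrm{Im}(J)}
\newcommand{\LK}{L_{K(1)}}

\title{Inertia groups and division by two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of a theorem of Burklund, Hahn and Senger: for $k>5/12$ and $m\gg0$, every exotic sphere in the inertia group of a $\lfloor km\rfloor$-connected closed $m$-manifold bounds a parallelizable manifold. The proof applies to all $k>2/5$, and one further step extends it to $k>1/3$, the range they conjectured. It rests on the observation that a $K(1)$-locally trivial class of large Adams filtration is divisible by a large power of $2$.
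\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $m\ge5$, let $\Theta_m$ be the group of oriented smooth manifolds homeomorphic to $S^m$, up to orientation-preserving diffeomorphism. Those that bound parallelizable manifolds form a subgroup $\bP_{m+1}$, which is zero for even $m$, and the quotient $\Theta_m/\bP_{m+1}$ embeds in the cokernel of $J$ \cite{KM}. The group $\Theta_m$ acts on oriented $m$-manifolds by connected sum, and our subject is the stabilizers of this action.

\begin{dfn}
The \emph{inertia group} $I(M)\subseteq\Theta_m$ of a smooth, closed, oriented $m$-manifold $M$ consists of those $\Sigma$ for which there is an orientation-preserving diffeomorphism $M\sharp\Sigma\cong M$.
\end{dfn}

Wall \cite{Wall} and Kosinski \cite{Kosinski} showed that $I(M)=0$ when $M$ is a stably frameable $(n-1)$-connected $2n$-manifold and $n\ge3$. For large $n$, the framing hypothesis was removed by Stolz \cite{Stolz} when $n\not\equiv1 \bmod 8$, and by Burklund, Hahn and Senger \cite{Boundaries} in general. The same three authors then reached manifolds whose connectivity is a fixed fraction, less than one half, of their dimension. Their main theorem \cite[Theorem 1.4]{Inertia} is the case $k>5/12$ of the following.

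\begin{thm}\label{thm:inertia}
For each real number $k>2/5$ there is an integer $N_k$ such that $I(M)\subseteq\bP_{m+1}$ for every $\lfloor km\rfloor$-connected, smooth, closed, oriented manifold $M$ of dimension $m\ge N_k$. In particular, $I(M)=0$ if $m$ is also even.
\end{thm}

It has a companion about boundaries, which for $k>5/12$ is \cite[Theorem 1.6]{Inertia}.

\begin{thm}\label{thm:boundary}
Let $k>2/5$ and $m\ge N_k$. If $\Sigma\in\Theta_m$ bounds a compact, smooth, $\lfloor km\rfloor$-connected manifold, then $\Sigma\in\bP_{m+1}$.
\end{thm}

Both follow from a statement about the Thom spectrum $\MO n$ of the $(n-1)$-connected cover $\BO n\to\mathrm{BO}$. In \cite[Theorems 1.7 and 3.1]{Inertia} it is proved for $2n-1\le m\le\frac{12}{5}n-\epsilon(n)$.

\begin{thm}\label{thm:unit}
There is a sublinear function $\epsilon(n)$ such that $\pi_m\Ss\to\pi_m\MO n$ has kernel $\ImJ$ whenever $n\le m\le\frac52n-\epsilon(n)$.
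\end{thm}

The strategy, due to Stolz, is to compare two bounds on Adams filtration, and the difficulty lies at the prime $2$. A brief argument shows that classes in the kernel have filtration at least $n/2-O(\log m)$. On the other side, classes of filtration above $m/4+o(m)$ are detected $K(1)$-locally \cite[Theorem B.7]{Boundaries}. These bounds give nothing once $m\ge2n$. The proof in \cite{Inertia} therefore raises the first bound, using a bar construction for $\MO n$, Goodwillie calculus, and a Toda bracket built from extended powers of synthetic spectra. We leave the first bound alone and lower the second, so that none of this analysis of $\MO n$ is needed.

\begin{thm}\label{thm:slope}
There is a function $\gamma(m)=m/5+o(m)$ such that, for $m\gg0$, the classes in $\pi_m\Ss_{(2)}$ of Adams filtration at least $\gamma(m)$ inject into $\pi_m\LK\Ss$.
\end{thm}

The idea is as follows. Mahowald's line of slope $1/5$ for the Moore spectrum $\Ss/2$ lets us divide a $K(1)$-locally trivial class of high filtration by $2$, at a bounded cost in filtration. By an observation of Burklund, $\pi_m\Ss_{(2)}$ is killed by $2^{e}$ with $e=o(m)$. So after $o(m)$ divisions we find that the class was zero.

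Theorems \ref{thm:inertia}--\ref{thm:slope} are proved in Sections \ref{sec:geometry}--\ref{sec:applications}. Section \ref{sec:sixth}, which they do not use, gives an improvement.

\begin{thm}\label{thm:sixth}
Theorem \ref{thm:slope} holds with $\gamma(m)=m/6+o(m)$. Theorem \ref{thm:unit} holds for $n\le m\le3n-\epsilon(n)$, and Theorems \ref{thm:inertia} and \ref{thm:boundary} hold for all $k>1/3$.
\end{thm}

This proves \cite[Conjecture 1.10]{Inertia}. It also proves \cite[Conjecture 1.9]{Inertia}, on the existence of a line of slope $1/6$, up to a sublinear error.

\begin{rmk}
Stolz foresaw that a better line for the sphere would have such consequences \cite[pp.~XX--XXI]{Stolz}, and Burklund has obtained the optimal slope at odd primes (see \cite[\S6]{Inertia}). Sections \ref{sec:geometry}--\ref{sec:background} contain known material, and the numerical comparison in Section \ref{sec:applications} follows \cite{Stolz,Inertia}. What is new, to our knowledge, is the division argument of Section \ref{sec:division} and the change of slope in Section \ref{sec:sixth}.

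No result of \cite{Inertia} is used. Like that paper, we quote general facts about the Adams filtration of the stable stems. At the prime $2$, its inputs were the nilpotence theorem and the bound of slope $1/4$. Ours are the nilpotence theorem and the line for $\Ss/2$. The latter is a statement about the classical Adams spectral sequence, although its written proofs use synthetic language.
\end{rmk}

\begin{rmk}
The error terms in our main theorem, as in \cite[Theorem 3.1]{Inertia}, come from the nilpotence theorem and are not explicit. We do not recover the supplementary numerical bounds of \cite[Theorem 3.2]{Inertia}, which give explicit values of $N_k$ for $k>13/30$.
\end{rmk}

\subsection*{Conventions}
When a prime $p$ is fixed, all spectra are $p$-local and $H=\mathrm{H}\F_p$. Let $T_1$ be the fiber of $\Ss\to H$ and put $T_s=T_1^{\otimes s}$. These spectra are connective, and the cofiber sequences $T_{s+1}\to T_s\to H\otimes T_s$ form the Adams tower. The classes of Adams filtration at least $s$ make up the image $F^s\pi_mX$ of $\pi_m(T_s\otimes X)\to\pi_mX$. If $X$ is bounded below and of finite type, then $\bigcap_sF^s\pi_mX=0$. The group $E_r^{s,m+s}$ is said to lie in stem $m$ and filtration $s$.

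\section{The bordism classes of highly connected manifolds}\label{sec:geometry}

In this section we recall the standard passage from the unit map of $\MO n$ to manifolds (cf.\ \cite[Satz 1.7]{Stolz}). Let $m\ge5$ and $3\le n\le m$.

The fiber of $\BO n\to\mathrm{BSO}$ has homotopy only in degrees $1,\dots,n-2$. By obstruction theory, the stable normal bundle of an oriented $(n-1)$-connected manifold has a lift to $\BO n$, unique up to homotopy. A closed $m$-manifold $M$ of this kind therefore determines a class
\[[M]\in\pi_m\MO n,\]
which depends only on its oriented diffeomorphism type. By uniqueness, the unit map sends any stable framing of $\Sigma\in\Theta_m$ to $[\Sigma]$. Since $[S^m]=0$, it follows that
\begin{equation}\label{eq:J}
\ImJ\subseteq\ker(\pi_m\Ss\to\pi_m\MO n).
\end{equation}

\begin{prop}\label{prop:geometry}
Suppose that equality holds in \eqref{eq:J}. If $\Sigma\in\Theta_m$ bounds a compact $(n-1)$-connected manifold, or lies in the inertia group of a closed $(n-1)$-connected manifold $M$, then $\Sigma\in\bP_{m+1}$.
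\end{prop}

\begin{proof}
In the first case $[\Sigma]=0$. In the second, the usual bordism from $M\sqcup\Sigma$ to $M\sharp\Sigma$ is homotopy equivalent to $M\vee\Sigma$, and so is $(n-1)$-connected. Hence $[M]+[\Sigma]=[M\sharp\Sigma]=[M]$, and again $[\Sigma]=0$.

By \cite[\S\S3--4]{KM}, $\Sigma$ is stably frameable, its framings represent a coset of $\ImJ$, and $\Sigma\in\bP_{m+1}$ if this coset contains zero. The coset lies in the kernel of the unit map, so it is $\ImJ$ itself.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:inertia} and \ref{thm:boundary}, given Theorem \ref{thm:unit}]
We may assume $k\le1/2$. Put $n=\lfloor km\rfloor+1$. Since $1/k<5/2$, we have $n\le m<n/k\le\frac52n-\epsilon(n)$ for large $m$, and Proposition \ref{prop:geometry} applies.
\end{proof}

\section{The Whitehead tower approach to the unit of $\MO n$}\label{sec:tower}

We now begin the proof of Theorem \ref{thm:unit}. This section bounds the Adams filtration of the kernel from below. Sections \ref{sec:background} and \ref{sec:division} bound the filtration of $K(1)$-locally trivial classes from above, and Section \ref{sec:applications} compares the two bounds.

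The argument here is Stolz's; see also \cite[Lemmas 10.18 and 10.19]{Boundaries}. Its input is the cohomology of the connective covers of $\mathrm{BO}$ and $\mathrm{BU}$. Write $\sigma_p(i)$ for the sum of the base $p$ digits of $i$.

\begin{thm}[Stong \cite{Stong}, Singer \cite{Singer}]\label{thm:stong}\
\begin{enumerate}
\item Let $r$ be the $t$-th positive integer with $\pi_r\mathrm{BO}\ne0$. As an algebra over the Steenrod algebra, $H^*(\BO r;\F_2)$ is generated by a class of degree $r$ and by classes of degrees $i$ with $\sigma_2(i-1)\ge t$.
\item Let $p$ be odd. As an algebra over the Steenrod algebra, $H^*(\BU{2j};\F_p)$ is generated by classes of degree less than $2j+2p-2$ and by classes of degrees $2i$ with $\sigma_p(i-1)\ge j-1$.
\end{enumerate}
\end{thm}

\begin{prop}[Stolz]\label{prop:stolz}
For every prime $p$ and all $m,n\ge3$, each class in the kernel of $\pi_m\Ss\to\pi_m\MO n$ has $\F_p$-Adams filtration at least
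\[\frac{n}{2p-2}-\log_p(m+1)-3.\]
\end{prop}

\begin{proof}
Put $q=2p-2$. If $p=2$, let $r_t$ be the $t$-th positive integer with $\pi_{r_t}\mathrm{BO}\ne0$. If $p$ is odd, let $r_t=tq+2$. In both cases $r_t\le tq+2$, and we claim that
\begin{equation}\label{eq:zero}
\widetilde H_i(\BO{r_{t+1}};\F_p)\to\widetilde H_i(\BO{r_t};\F_p)\quad\text{is zero for }i<p^t.
\end{equation}
Indeed, $\sigma_p(i-1)\ge t(p-1)$ forces $i\ge p^t$. So the generators of the second kind in Theorem \ref{thm:stong} lie outside this range, while those of the first kind pull back to zero for reasons of connectivity. This proves \eqref{eq:zero} for $p=2$, and its analog for $\mathrm{BU}$ when $p$ is odd. In the latter case, complexification $\BO r\to\BU r$ is injective on mod $p$ homology, because its composite with realification is multiplication by $2$. The claim follows.

Next, suppose that a map of spectra $X\to X'$ is zero on mod $p$ homology in degrees at most $m$. Since $T_s$ is connective, the K\"unneth formula shows that $T_s\otimes X\to T_s\otimes X'$ is zero on $H_m$. Therefore $F^s\pi_mX$ maps into $F^{s+1}\pi_mX'$.

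Let $G_r$ be the fiber of $\Ss\to\MO r$. For $r\ge2$, the Thom isomorphism gives $H_iG_r\cong\widetilde H_{i+1}\BO r$, naturally in $r$. Put $a=\lfloor\log_p(m+1)\rfloor+1$ and $b=\lfloor(n-2)/q\rfloor$. Then $b-a$ is at least the asserted bound, so we may assume $b>a$. A class in the kernel comes from $\pi_mG_n$, and $G_n\to\Ss$ factors as
\[G_n\to G_{r_b}\to G_{r_{b-1}}\to\dots\to G_{r_a}\to\Ss.\]
By \eqref{eq:zero}, each of the $b-a$ middle maps raises Adams filtration on $\pi_m$.
\end{proof}

\section{Background at the prime $2$}\label{sec:background}

Here we collect the facts needed for the division argument. In this section and the next, $p=2$.

\subsection{The Moore spectrum}
The following result was announced by Mahowald \cite{Mahowald} and proved, with slightly weaker constants, in \cite[Proposition 15.8]{Boundaries}. We quote the constants of Chang \cite[Theorems 1 and 4]{Chang}; their values are unimportant.

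\begin{thm}[Mahowald, Burklund--Hahn--Senger, Chang]\label{thm:moore}
Let $m\ge25$.
\begin{enumerate}
\item In the Adams spectral sequence of $\Ss/2$, we have $E_5^{s,m+s}=E_\infty^{s,m+s}$ for $s\ge m/5+5$.
\item The map $F^s\pi_m(\Ss/2)\to\pi_m\LK(\Ss/2)$ is bijective for $m/5+5\le s\le m/2-3/2$.
\end{enumerate}
\end{thm}

A bound on the lengths of differentials has a standard meaning in the Adams tower.

\begin{lem}\label{lem:length}
Let $X$ be a finite spectrum, $s\ge0$ and $c\ge1$. Suppose that no nonzero Adams differential of length greater than $c$ has its target in stem $m$ and filtration at least $s+c$. Then any $y\in\pi_m(T_{s+c}\otimes X)$ that maps to zero in $\pi_mX$ maps to zero in $\pi_m(T_s\otimes X)$.
\end{lem}

\begin{proof}
If not, there is some $t<s$ such that $y$ has nonzero image $y'$ in $\pi_m(T_{t+1}\otimes X)$ and zero image in $\pi_m(T_t\otimes X)$. Then $y'$ is the boundary of a class $w\in\pi_{m+1}(H\otimes T_t\otimes X)$ on the $E_1$-page. As $y'$ has finite Adams filtration, there is a largest $u$ such that $y'$ lifts to $T_u\otimes X$, and $u\ge s+c$. By the definition of the differentials, $d_{u-t}(w)\ne0$. But $u-t>c$.
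\end{proof}

\subsection{Torsion exponents}
Hopkins and Smith deduced from the nilpotence theorem \cite{DHS} that there is a function $g(m)=o(m)$ such that every nonzero class in $\pi_m\Ss$ has Adams--Novikov filtration at most $g(m)$; see \cite[Theorem 3.30]{MathewDescent}. Burklund \cite[\S2]{Burklund} drew the following consequence. We include his argument, phrased in terms of an Adams operation.

\begin{prop}[Burklund]\label{prop:exponent}
There is a function $e(m)=o(m)$ such that $2^{e(m)}\pi_m\Ss=0$ for $m>0$.
\end{prop}

\begin{proof}
Let $\psi$ be the ring endomorphism of the $2$-local spectrum $\MU$ that sends the complex orientation $x$ to $[3](x)/3$. It acts on $\pi_{2u}\MU$ by $3^u$. Hence $\psi^{\otimes(s+1)}$ acts by $3^u$ on the torsion-free group $\pi_{2u}\MU^{\otimes(s+1)}$, as one checks rationally. These maps form an endomorphism of the Adams--Novikov resolution covering the identity of $\Ss$, so they induce the identity on the $E_2$-page. Thus $E_2^{s,2u}$ is killed by $3^u-1$, whose $2$-adic valuation is at most $2+\nu_2(u)$.

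The group $\pi_m\Ss$ is filtered by subquotients of the $E_2^{s,2u}$ with $2u=m+s$ and $0\le s\le g(m)$. Here $u$ runs through at most $g(m)+1$ consecutive positive integers, none exceeding $m+g(m)$. The sum of $\nu_2(u)$ over $N$ consecutive positive integers not exceeding $U$ is at most $N+\log_2U$. So we may take $e(m)=3g(m)+3+\lceil\log_2(m+g(m))\rceil$.
\end{proof}

\section{Bounding Adams filtrations by dividing by $2$}\label{sec:division}

In this section we prove Theorem \ref{thm:slope}. To divide repeatedly, we need each quotient to be $K(1)$-locally trivial again. This is arranged by working in the tower of fibers
\[C_s=\mathrm{fib}(T_s\to\Ss\to\LK\Ss).\]
For finite $X$, the spectrum $C_s\otimes X$ is the fiber of $T_s\otimes X\to\LK X$.

\begin{dfn}\label{dfn:gap}
Let $0<\mu<1/2$. A finite spectrum $X$ has a \emph{gap of slope $\mu$} if there is an integer $c\ge1$ such that
\[\pi_m(C_{s+c}\otimes X)\to\pi_m(C_s\otimes X)\]
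is zero whenever $\mu m+c\le s\le m/2-c$. Any larger $c$ then has the same property.
\end{dfn}

\begin{lem}\label{lem:gap}
The Moore spectrum $X=\Ss/2$ has a gap of slope $1/5$.
\end{lem}

\begin{proof}
Let $m/5+6\le s\le m/2-6$, which forces $m\ge40$. Take a class in $\pi_m(C_{s+6}\otimes X)$, and let $y$ be its image in $\pi_m(T_{s+6}\otimes X)$. Then $y$ maps to zero in $\pi_m\LK X$, hence in $\pi_mX$ by Theorem \ref{thm:moore}(2). By Theorem \ref{thm:moore}(1) and Lemma \ref{lem:length}, it maps to zero in $\pi_m(T_s\otimes X)$.

It remains to see that $\pi_m(C_s\otimes X)\to\pi_m(T_s\otimes X)$ is injective. This holds because $\pi_{m+1}(T_s\otimes X)\to\pi_{m+1}\LK X$ is surjective, again by Theorem \ref{thm:moore}(2).
\end{proof}

\begin{prop}\label{prop:division}
Suppose that $\Ss/2$ has a gap of slope $\mu$. Then there is a function $\gamma(m)=\mu m+o(m)$ such that $F^{\gamma(m)}\pi_m\Ss\to\pi_m\LK\Ss$ is injective for $m\gg0$.
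\end{prop}

\begin{proof}
Let $c$ be as in Definition \ref{dfn:gap}, let $e=e(m)$, and put
\[s_j=\lceil\mu m\rceil+(j+1)c,\qquad\gamma(m)=s_e.\]
Since $e=o(m)$, we have $\gamma(m)=\mu m+o(m)$, and $s_e\le m/2$ for large $m$. So for $0\le j<e$ the composite
\[\pi_mC_{s_{j+1}}\to\pi_mC_{s_j}\to\pi_m(C_{s_j}\otimes\Ss/2),\]
which factors through $\pi_m(C_{s_{j+1}}\otimes\Ss/2)$, is zero. In other words, $\pi_mC_{s_{j+1}}$ maps into $2\,\pi_mC_{s_j}$. It follows that $\pi_mC_{s_e}$ maps into $2^e\pi_mC_{s_0}$, and from there into $2^e\pi_m\Ss=0$. But the image of $\pi_mC_{s_e}$ in $\pi_m\Ss$ is exactly the kernel of $F^{s_e}\pi_m\Ss\to\pi_m\LK\Ss$.
\end{proof}

Lemma \ref{lem:gap} and Proposition \ref{prop:division} together prove Theorem \ref{thm:slope}.

\section{Applications of the filtration bounds}\label{sec:applications}

We now finish the proof of Theorem \ref{thm:unit}. At odd primes, Proposition \ref{prop:stolz} is already strong enough for the known vanishing lines. For odd $p$, let $\Gamma_p(m)$ be the largest Adams filtration of a class in $\pi_m\Ss_{(p)}$ outside $\ImJ$, or zero if there is no such class. There is none when $0<m<2p^2-2p-2$ \cite[Chapter 4]{Ravenel}. Burklund \cite[Theorem B.7]{Boundaries} proved that, for each fixed odd $p$,
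\begin{equation}\label{eq:B}
\Gamma_p(m)\le\frac{2p-1}{2p^2-2}\cdot\frac{m}{2p-2}+o(m).
\end{equation}
For uniformity in $p$ we use the bound of Gonz\'alez \cite[Theorem 5.1]{Gonzalez}, valid for $p\ge5$:
\begin{equation}\label{eq:G}
\Gamma_p(m)\le\frac{2p-1}{p^2-p-1}\cdot\frac{m}{2p-2}+3+\log_p(m+2).
\end{equation}
At the prime $2$ we need the classical fact that, for $m\ge2$, the image of $J$ maps onto the kernel of $\pi_m\LK\Ss\to\pi_m\mathrm{KO}^\wedge_2$ \cite{Adams}, \cite[\S4]{Bousfield}.

By Lemma \ref{lem:gap}, Theorem \ref{thm:unit} is the case $\mu=1/5$ of the next result.

\begin{prop}\label{prop:final}
Suppose that $\Ss/2$ has a gap of slope $\mu\ge1/6$. Then there is a sublinear function $\epsilon(n)$ such that the kernel $K$ of $\pi_m\Ss\to\pi_m\MO n$ is $\ImJ$ whenever $n\le m\le\frac{n}{2\mu}-\epsilon(n)$.
\end{prop}

\begin{proof}
It suffices to fix $\delta>0$ and treat $n\le m\le(\frac1{2\mu}-\delta)n$ for all large $n$. Note that $m\le3n$. By \eqref{eq:J}, we need only show that $K_{(p)}\subseteq\ImJ$ for each $p$, with a threshold on $n$ independent of $p$. By Proposition \ref{prop:stolz}, every class in $K_{(p)}$ has Adams filtration at least
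\[\lambda_p=\frac{n}{2p-2}-\log_p(3n+1)-3.\]

\emph{The prime $2$.} The function of Proposition \ref{prop:division} satisfies $\gamma(m)\le n/2-\mu\delta n+o(n)$, which is less than $\lambda_2$ for large $n$. Hence $K_{(2)}$ injects into $\pi_m\LK\Ss$. It maps to zero in $\pi_m\mathrm{KO}^\wedge_2$, because the unit of $\mathrm{KO}$ factors through $\MO n\to\mathrm{MSpin}$ \cite{ABS}. So each $x\in K_{(2)}$ has the same $K(1)$-local image as some $y\in\ImJ_{(2)}\subseteq K_{(2)}$, and injectivity gives $x=y$.

\emph{The primes $3$ and $5$.} Here $3(2p-1)/(2p^2-2)\le15/16$, so \eqref{eq:B} gives $\Gamma_p(m)<\lambda_p$ for large $n$.

\emph{The primes $p\ge7$.} We may assume $2p^2-2p-2\le m$, so that $p\le\sqrt{3n}$. Since $3(2p-1)/(p^2-p-1)\le39/41$, the bound \eqref{eq:G} gives
\[\lambda_p-\Gamma_p(m)\ge\frac{n}{41(p-1)}-2\log_p(3n+2)-6\ge\frac{\sqrt n}{41\sqrt3}-2\log_7(3n+2)-6.\]
The right side does not involve $p$ and is positive for large $n$.
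\end{proof}

This completes the proofs of Theorems \ref{thm:inertia}, \ref{thm:boundary} and \ref{thm:unit}.

\section{Lowering the slope}\label{sec:sixth}

In this section we prove Theorem \ref{thm:sixth}, by showing that $\Ss/2$ has a gap of slope $1/6$. Again $p=2$. We first observe that $\Ss/2$ may be traded for any other finite spectrum of type $1$. This is an elementary relative of the genericity theorems of \cite{HPS} and \cite[\S13]{Boundaries}.

\begin{lem}\label{lem:thick}
If one finite spectrum of type $1$ has a gap of slope $\mu$, then all of them do.
\end{lem}

\begin{proof}
Any two finite spectra of type $1$ generate the same thick subcategory \cite[Theorem 7]{HS}, so it suffices to show that having a gap of slope $\mu$ is a thick condition. It passes to retracts, and to shifts after enlarging $c$. Let $X'\to X\to X''$ be a cofiber sequence in which $X'$ and $X''$ have gaps with constants $c'$ and $c''$. Put $c=c'+c''$, and let $\mu m+c\le s\le m/2-c$. A class in $\pi_m(C_{s+c}\otimes X)$ maps to zero in $\pi_m(C_{s+c'}\otimes X'')$. Its image in $\pi_m(C_{s+c'}\otimes X)$ therefore lifts to $\pi_m(C_{s+c'}\otimes X')$, and the lift maps to zero in $\pi_m(C_s\otimes X')$.
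\end{proof}

We choose the replacement by the familiar device, used in \cite{HS}, of killing Margolis homology with a tensor factor.

\begin{lem}\label{lem:complex}
There is a finite spectrum $X$ of type $1$ and a cofiber sequence $\Sigma^2X\xrightarrow{v}X\to Z$ such that $H_*v=0$, $\LK Z=0$, and, for some constant $c_0$, the Adams $E_2$-page of $Z$ vanishes in stem $m$ and filtration $s\ge m/6+c_0$.
\end{lem}

\begin{proof}
Davis and Mahowald \cite[Theorem 1.2]{DM} constructed a self-map $\Sigma^2Y\to Y$ of $Y=\Ss/2\otimes\Ss/\eta$ which is a $K(1)$-equivalence and is zero on homology. Its cofiber $A_1$ has cohomology free of rank one over $\mathcal A(1)$. There is also a finite spectrum $D$ with even cells whose cohomology is, as an $\mathcal A(2)$-module, the double of $\mathcal A(1)$ \cite[\S4]{MathewTmf}. Put $X=Y\otimes D$ and $Z=A_1\otimes D$. Only the vanishing line needs proof.

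The operations $Q_0$ and $Q_1$ are primitive and act acyclically on $H^*A_1$, hence on $H^*Z$. The operation $P^1_2$ acts on $H^*D$ as $Q_1$ acts on $\mathcal A(1)$, so acyclically. Its coproduct is $P^1_2\otimes1+Q_1\otimes Q_1+1\otimes P^1_2$, and $Q_1$ is zero on $H^*D$. By the K\"unneth formula, $P^1_2$ acts acyclically on $H^*Z$ as well. These three are all the operations $P^a_b$ with $a<b$ of degree less than $7$. The theorem of Anderson and Davis \cite{AD} says that a bounded below module on which they act acyclically has $\mathrm{Ext}^{s,t}_{\mathcal A}=0$ whenever $7s-t$ exceeds some constant. Now take $t=m+s$.
\end{proof}

\begin{prop}\label{prop:sixth}
The Moore spectrum $\Ss/2$ has a gap of slope $1/6$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:thick} it suffices to prove this for the spectrum $X$ of Lemma \ref{lem:complex}. By Lemmas \ref{lem:gap} and \ref{lem:thick}, $X$ has a gap of slope $1/5$, with a constant $c$ that we may take to be at least $c_0$. Let $P(m,s)$ be the statement that $\pi_m(C_{s+c}\otimes X)\to\pi_m(C_s\otimes X)$ is zero. We claim that
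\[P(m+2,s+1)\implies P(m,s)\qquad\text{whenever}\qquad m/6+c\le s\le m/2-c.\]
This will suffice: if $(m,s)$ lies in this region, then so does $(m+2j,s+j)$ for every $j\ge0$, and for large $j$ that point lies in the gap of slope $1/5$.

To prove the claim, let $y\in\pi_m(C_{s+c}\otimes X)$. The cofiber of $C_{s+c+1}\to C_{s+c}$ is $H\otimes T_{s+c}$, and $H_*v=0$, so $vy$ lifts to $\pi_{m+2}(C_{s+c+1}\otimes X)$. By $P(m+2,s+1)$, the image $y'\in\pi_m(C_{s+1}\otimes X)$ of $y$ satisfies $vy'=0$. Thus $y'$ is the boundary of a class
\[z\in\pi_{m+3}(C_{s+1}\otimes Z)=\pi_{m+3}(T_{s+1}\otimes Z),\]
where the equality holds because $\LK Z=0$. The $E_2$-page of $Z$ vanishes in stem $m+3$ and all filtrations at least $s+1$. So $z$ maps to zero in $\pi_{m+3}Z$, and by Lemma \ref{lem:length}, with constant $1$, it maps to zero in $\pi_{m+3}(T_s\otimes Z)=\pi_{m+3}(C_s\otimes Z)$. Hence $y$ maps to zero in $\pi_m(C_s\otimes X)$.
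\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sixth}]
Apply Propositions \ref{prop:division} and \ref{prop:final} with $\mu=1/6$. The deduction at the end of Section \ref{sec:geometry} then works whenever $1/k<3$.
\end{proof}

\end{document}
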